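\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sS}{\mathcal S}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sym}{Sym}

\title[Multiplication by $N$ on Lagrangian fibrations]{Multiplication by $N$ on Lagrangian fibrations up to rational homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:M\to B$ be a Lagrangian fibration of a holomorphic symplectic manifold, with $f$ a proper K\"ahler morphism and $B$ a complex manifold. We prove that the direct image of Sullivan's algebra of rational differential forms on $M$ is quasi-isomorphic to a sheaf of commutative differential graded algebras with a second grading, which splits the perverse filtration. Thus, in rational homotopy theory, multiplication by $N$ extends across the singular fibres. It follows that the rational homotopy type of every fibre has positive weights. Passing to the derived category gives the multiplicative decomposition conjectured by Maulik, Shen and Yin.
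\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a proper holomorphic map $f:M\to B$ onto a complex manifold of dimension $n$, let $\sA_f$ be the sheaf on $B$ associated to
$U\mapsto A_{\mathrm{PL}}(f^{-1}U)$,
where $A_{\mathrm{PL}}$ is Sullivan's functor of rational polynomial forms \cite{Su}. It is a sheaf of commutative differential graded algebras, or cdgas, whose underlying complex represents $Rf_*\Q$. By a \emph{weight grading} for $f$ we mean a quasi-isomorphism of sheaves of cdgas
\[
A\,=\,\bigoplus_{k\ge0}A_k\,\longrightarrow\,\sA_f ,
\]
where $dA_k\subset A_k$ and $A_kA_l\subset A_{k+l}$, and where $A_k[n+k]$ is a perverse sheaf for each $k$. Such an $A$ has for every integer $N$ an endomorphism $[N]$, equal to $N^k$ on $A_k$. The basic example is an abelian scheme, where $[N]$ corresponds to multiplication by $N$.

A weight grading gives in particular a \emph{multiplicative decomposition}, that is, an isomorphism in the derived category between $Rf_*\Q$ and the sum of its shifted perverse cohomology sheaves for which cup product is homogeneous. For abelian schemes this decomposition goes back to Deninger and Murre \cite{DM}. Voisin showed that a smooth projective morphism need not have one \cite{Vo}. Bae, Maulik, Shen and Yin showed that it can fail even for the compactified Jacobians of a family of integral curves with at most one node \cite{BMSY}.

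Lagrangian fibrations are expected to behave like abelian schemes. Shen and Yin proved that the cohomology ring of a compact hyper-K\"ahler manifold with a Lagrangian fibration has a second grading which splits the perverse filtration \cite{SY}. Maulik, Shen and Yin proved that perverse truncation is compatible with cup product for dualizable abelian fibrations \cite{MSY1}. They have recently conjectured that every Lagrangian fibration has a multiplicative decomposition \cite[Conjecture~0.2]{MSY2}, and have proved this for Lagrangian compactified Jacobians of integral locally planar curves \cite[Theorem~0.7]{MSY2}. They point out that multiplication by $N$ itself is not available, since the closure of its graph is not compatible with cup product \cite[\S1.4]{MSY2}.

We show here that multiplication by $N$ does exist up to rational homotopy. This goes beyond the above results in three respects:
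\begin{itemize}
\item the grading is constructed on a commutative algebra of cochains, so that it governs Massey products and homotopy groups as well as cup product;
\item the singular fibres are arbitrary, and may be reducible or non-reduced;
\item no section, dual fibration or Poincar\'e sheaf is needed, and $M$ need be neither compact nor algebraic.
\end{itemize}
The first point is not a formality. Consider a family of curves of genus at least two over a punctured disc, with monodromy the Dehn twist about an essential separating curve. The total space has the cohomology ring of a product (see \cite{Jo}), and the family has a multiplicative decomposition. It has no weight grading, because the twist is trivial on the homology of the fibre but not on the Malcev completion of its fundamental group.

Let $M$ be a connected complex manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$. By a \emph{Lagrangian fibration} we mean a proper holomorphic map $f:M\to B$ with connected fibres onto a complex manifold of dimension $n$, such that the irreducible components of the fibres are Lagrangian, and such that $f$ is a K\"ahler morphism. The last condition means that there is a closed real $(1,1)$-form $\eta$ on $M$ which, locally on $B$, becomes K\"ahler after adding the pullback of a K\"ahler form. By a theorem of Matsushita \cite{Ma}, it suffices that the general fibre be Lagrangian.

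Our result is the following (see Theorem~\ref{t:main}).

\begin{thm}\label{ti}
Every Lagrangian fibration has a weight grading.
\end{thm}

Theorem~\ref{ti} contains Conjecture~0.2 of \cite{MSY2}. It also shows that the rational homotopy type of every fibre has positive weights, and hence that a simply connected fibre has continuous self-maps which realise $[N]$.

The grading is obtained by intersecting two opposite multiplicative filtrations. One is the perverse filtration. We make it multiplicative, with all higher homotopies, by means of the tori which act near each fibre. The freeness and dimension estimates used for this are modelled on those in Ng\^o's support theorem \cite{Ng}. The other is the Hodge filtration of a formal deformation of $M$ in the direction of $\eta$. That the two are opposite is deduced from Schnell's relative hard Lefschetz theorem for the symplectic form \cite{Sc}. It is a local form of the relation between perverse and Hodge filtrations found for compact $M$ in \cite{SY} and \cite{HLSY}.

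\section{Torus actions and the perverse filtration}

Throughout, $f:M\to B$ is a Lagrangian fibration, with $\sigma$ and $\eta$ as above. We write $F_b$ for the fibre above $b$, and $B^\circ$ for the open set over which $f$ is smooth. The fibres over $B^\circ$ are complex tori. Put $K=Rf_*\C$.

The decomposition theorem for proper K\"ahler morphisms (\cite{Sa}, see also \cite{Mo}) gives
\begin{equation}\label{e:dec}
K\,\simeq\,\bigoplus_{k=0}^{2n}K_k ,
\end{equation}
where $K_k[n+k]$ is a direct sum of intersection complexes, and where $\eta^j$ induces an isomorphism $K_{n-j}\simeq K_{n+j}[2j]$. The perverse filtration is given by $P_kK=\bigoplus_{j\le k}K_j$. It is independent of \eqref{e:dec} and defined over $\Q$.

\begin{lem}\label{l:bounds}
Let $i_b$ be the inclusion of a point of $B$. Then $i_b^*K_k$ has cohomology only in degrees between $k$ and $2k$, and $i_b^!K_k$ has cohomology only in degrees $\ge2k$. Further $K_0=\C_B$, and $R^1f_*\R$ is the direct image of its restriction to $B^\circ$.
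\end{lem}

\begin{proof}
The lower bound for $i_b^*K_k$ holds because $K_k[n+k]$ is perverse. Since the fibres have dimension $n$, every $K_k$ has cohomology only in degrees $\le2n$. This gives the upper bound for $k\ge n$, and for $k<n$ we use $K_k\simeq K_{2n-k}[2n-2k]$. By Verdier duality $H^j(i_b^!K_k)$ is dual to $H^{4n-j}(i_b^*K_{2n-k})$, which is $0$ for $j<2k$.

It follows that $K_0=f_*\C=\C_B$, and that $R^1f_*\C$ is the cohomology sheaf in degree $-n$ of $K_1[n+1]$. Only the intersection complexes with support $B$ contribute to this sheaf, and the last statement follows.
\end{proof}

Fix a complex analytic Whitney stratification of $B$, with connected strata, for which $K$ is constructible. Fix also a locally finite triangulation of $B$ for which each stratum is a union of open simplices. Let $\sS$ be the set of simplices, ordered by inclusion. For $s$ in $\sS$, write $U_s$ for its open star, $z(s)$ for the complex dimension of the stratum which contains its interior, and
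\[
M_s=f^{-1}(U_s),\qquad \Lambda_s=H^1(M_s,\R).
\]
Then $\dim s\le2z(s)$, and $M_{s'}\subset M_s$ for $s\le s'$. For $b$ in the interior of $s$ we have $H^*(M_s)=H^*(F_b)$. Define an alternating form on $\Lambda_s$ by
\[
\langle\alpha,\alpha'\rangle\,=\,\int_F\alpha\wedge\alpha'\wedge\eta^{n-1},
\]
where $F$ is any smooth fibre in $M_s$.

\begin{lem}\label{l:torus}
There is a compact torus $T_s$ with Lie algebra $\Lambda_s$ which acts on $M_s$ over $U_s$, with the following properties.
\begin{enumerate}
\item The vector field $X_\alpha$ defined by $\alpha\in\Lambda_s$ is compatible with restriction from $M_s$ to $M_{s'}$.
\item The contraction of $X_\alpha$ with an invariant closed $1$-form of class $\alpha'$ is the constant $\langle\alpha,\alpha'\rangle$.
\end{enumerate}
The form $\langle\ ,\ \rangle$ on $\Lambda_s$ has rank at least $2z(s)$.
\end{lem}

\begin{proof}
On a smooth fibre $F$, identify $H_1(F,\R)$ with the space of translation invariant real vector fields. Define $X_\alpha$ on $F$ as the homology class dual to $\alpha\wedge\eta^{n-1}$, with the sign for which (2) holds.

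To extend $X_\alpha$ to $M_s$, represent $\alpha$ by a closed form and consider the current
\[
\theta=f_*(\alpha\wedge\sigma\wedge\eta^{n-1})
\]
on $U_s$. It is closed and of type $(1,0)$, and hence is a holomorphic $1$-form. Let $u$ be a tangent vector at a point of $B^\circ$ with fibre $F$. Contraction of $\sigma$ with a lift of $u$ gives a holomorphic $1$-form $\sigma_u$ on $F$, and
\[
\theta(u)=\pm\int_F\alpha\wedge\sigma_u\wedge\eta^{n-1}=\pm\sigma_u(X_\alpha).
\]
Thus the $(1,0)$-part of $X_\alpha$ corresponds under $\sigma$ to $\pm f^*\theta$, and $X_\alpha$ extends.

By continuity the $X_\alpha$ commute and are tangent to the fibres, and they are complete because $f$ is proper. By Lemma~\ref{l:bounds} and hard Lefschetz on $F$, the map $\alpha\mapsto X_\alpha|_F$ identifies $\Lambda_s$ with the invariants of $\pi_1(U_s\cap B^\circ)$ in $H_1(F,\R)$. The integral invariants form a lattice in $\Lambda_s$. The flow of any of them at time $1$ is the identity over $B^\circ$, and hence everywhere. This gives $T_s$, with (1) and (2).

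The rank of the form on $H^1(F_b,\R)$ is constant as $b$ varies in a stratum. We may therefore compute it at the centre $b$ of a small ball $Z$ around a general point of the stratum. Then $f^{-1}(Z)$ has a resolution $Y$ which is smooth over $Z$, with $Y_b$ a resolution of $F_b$. The pullback of $\sigma$ to each fibre of $Y$ is $0$. As above, each $u\in T_bZ$ thus defines a holomorphic $1$-form $\sigma_u$ on $Y_b$. If $u\ne0$ then $\sigma_u\ne0$, because at a general point of $F_b$ a lift of $u$ does not lie in the Lagrangian subspace tangent to $F_b$.

We show that the class of $\sigma_u$ comes from $H^1(F_b,\C)$. Let $c$ be a rational $1$-cycle on $Y_b$ which bounds in $F_b$. Using a smooth trivialisation of $Y$, transport it along a path from $b$ to a point $b'$ of $Z$. It sweeps out a cylinder $C$, and ends at a cycle which bounds in $F_{b'}$, since both fibres have the homology of $f^{-1}(Z)$. We may suppose all chains subanalytic. Adding to $C$ chains in the two fibres gives a $2$-cycle of $f^{-1}(Z)$, which is homologous to a cycle in $F_b$. Since $\sigma$ has integral $0$ over subanalytic chains in a fibre, it follows that $\int_C\sigma=0$. Differentiating with respect to $b'$ gives $\int_c\sigma_u=0$, as required.

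Choose $\alpha_u\in H^1(F_b,\C)$ with image $\sigma_u$, depending linearly on $u$. A nearby smooth fibre is homologous to $\sum m_iF_i$, where the $F_i$ are the components of $F_b$ and $m_i>0$. Computing the integrals on $Y_b$ gives
\[
\langle\alpha_u,\alpha_{u'}\rangle=0,\qquad \sqrt{-1}\,\langle\alpha_u,\overline{\alpha}_u\rangle>0\quad(u\ne0).
\]
The $\alpha_u$ and $\overline\alpha_u$ therefore span a non-degenerate subspace of dimension $2z(s)$.
\end{proof}

We use the language of \cite{Lu} for commutative algebras up to coherent homotopy. Write $\sD$ for the symmetric monoidal $\infty$-category of functors from $\sS$ to the derived $\infty$-category of $\C$. By taking sections over the $U_s$, we regard bounded complexes on $B$ which are constructible for the triangulation as objects of $\sD$. Thus $K$ is the commutative algebra $s\mapsto\sA(M_s)$, where $\sA$ denotes complex valued smooth forms.

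For $X$ in $\sD$, write $X^!_s$ for the fibre of $X_s\to\operatorname{holim}_{s'>s}X_{s'}$. We have $K^!_s=i_b^!K[\dim s]$ for $b$ in the interior of $s$. Hence by Lemma~\ref{l:bounds}
\begin{equation}\label{e:bounds}
H^i((K_k)_s)=0\ \text{ for }i>2k,\qquad H^i((K_k)^!_s)=0\ \text{ for }i<2k-2z(s).
\end{equation}

Filtering $X$ by the dimension of the simplices shows that $\RHom(X,Y)$ has a finite filtration, with graded pieces products of the complexes
\begin{equation}\label{e:cells}
\RHom(X_s,Y^!_s).
\end{equation}
Let $\sD_{\le k}$ consist of the $X$ with $H^i(X_s)=0$ for $i>k+n-z(s)$. It is the lower half of a $t$-structure on $\sD$, obtained by gluing \cite[\S1.4, \S2.1]{BBD}. The support and cosupport conditions for perverse sheaves, together with \eqref{e:cells}, show that the truncation of $K$ to $\sD_{\le k}$ is $P_kK$.

\begin{lem}\label{l:perv}
The perverse filtration $(P_kK)_{k\in\Z}$ has a structure of commutative algebra in the $\infty$-category $\Fun(\Z,\sD)$ of filtered objects of $\sD$, whose underlying commutative algebra is $K$.
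\end{lem}

\begin{proof}
By a $\Lambda$-complex we mean a functor $X$ from $\sS$ to complexes of $\C$-vector spaces, together with operators $\iota_\alpha$ of degree $-1$ on $X_s$, linear in $\alpha\in\Lambda_s$ and compatible with restriction, which anticommute with $d$ and with one another. By a filtered $\Lambda$-complex we mean one with an exhaustive increasing filtration for which $\iota_\alpha$ sends the $k$th step into the $(k-1)$th. On a tensor product $\iota_\alpha$ acts as a derivation.

Inverting quasi-isomorphisms and filtered quasi-isomorphisms gives symmetric monoidal $\infty$-categories $\sC$ and $\sC^{\mathrm{fil}}$. They are the categories of modules in $\sD$ and in $\Fun(\Z,\sD)$ over the exterior algebra
\[
H=\bigoplus_j\bigl(\textstyle\bigwedge^j\Lambda_\C\bigr)[j],
\]
where the $j$th summand has filtration degree $-j$. Forgetting the filtration or the $\iota_\alpha$ defines symmetric monoidal functors.

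We first lift $K$ to a commutative algebra $E$ in $\sC$. Let $E_s$ be the Thom--Whitney algebra of families of elements of
\[
A_{\mathrm{PL}}(\Delta^p)\otimes\sA(M_{s_p})^{T_{s_0}},\qquad s\le s_0<\dots<s_p,
\]
which are compatible with restriction to faces. Here $A_{\mathrm{PL}}(\Delta^p)$ denotes the polynomial forms on the standard simplex. Contraction with $X_\alpha$ for $\alpha\in\Lambda_s$ is a derivation of $E_s$. It anticommutes with $d$, because the forms are invariant. If $E'$ is defined in the same way without taking invariants, then
\[
E_s\longrightarrow E'_s\longleftarrow\sA(M_s)
\]
are quasi-isomorphisms of cdgas, natural in $s$. The first is one because the tori are compact and connected, and the second because $s$ is the least element of the indexing set.

We next lift $E$, as an object only, to $\sC^{\mathrm{fil}}$. The filtered objects of $\sD$ with $k$th step in $\sD_{\le k}$ for all $k$ form a coreflective subcategory, with coreflection given by truncating each step. This subcategory is stable under tensor product with $H$, since $(\bigwedge^j\Lambda_\C)[j]\otimes\sD_{\le k+j}\subset\sD_{\le k}$. The coreflection therefore lifts to $H$-modules. Applying it to $E$ with the constant filtration gives an object $\widetilde E$ of $\sC^{\mathrm{fil}}$ above $E$, whose underlying filtered object is $(P_kK)$.

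It will now suffice to show that for every $r\ge0$ the cone of
\begin{equation}\label{e:cone}
\RHom_{\sC^{\mathrm{fil}}}(\widetilde E^{\otimes r},\widetilde E)\longrightarrow\RHom_{\sC}(E^{\otimes r},E)
\end{equation}
has cohomology only in degrees $\ge2$. Indeed \eqref{e:cone} then induces an equivalence of mapping spaces. Thus the endomorphism $\infty$-operads of $\widetilde E$ and $E$ are equivalent, and the commutative algebra structure of $E$ lifts to $\widetilde E$.

By \eqref{e:cells}, which applies equally to $H$-modules, we may fix $s$ and replace both sides of \eqref{e:cone} by the derived homomorphisms over $H_s$ from $\widetilde E_s^{\otimes r}$ to $\widetilde E^!_s$. We compute these by the Koszul resolution. Put
\[
U=\gr^PH^*(K_s),\qquad U'=\gr^PH^*(K^!_s),\qquad Q=\Hom(U^{\otimes r},U').
\]
By \eqref{e:dec}, $U$ and $U'$ are also the cohomology of the associated graded complexes. The three spaces are finite-dimensional and bigraded, by cohomological degree $i$ and perverse degree $k$, and $\iota_\alpha$ acts on them with bidegree $(-1,-1)$. Consider the Koszul complex
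\begin{equation}\label{e:koszul}
Q\otimes\Sym(\Lambda_s^\vee),
\end{equation}
where $\Lambda_s^\vee$ has bidegree $(2,1)$. Its differential is $\sum\iota_\alpha\otimes\alpha^\vee$, with $\alpha$ running over a basis, and has bidegree $(1,0)$. Filtered morphisms correspond to the part with $k\le0$. Filtering the cone first by the degree in $\Sym(\Lambda^\vee_s)$ and then by $k$, we find that its cohomology is bounded by that of the part of \eqref{e:koszul} with $k\ge1$. The spectral sequences converge, because only finitely many symmetric powers contribute to each degree. It thus remains to prove that
\begin{equation}\label{e:ineq}
i\ge2k\quad\text{on the cohomology of \eqref{e:koszul}.}
\end{equation}

By \eqref{e:bounds} we have $i\ge2k-2z$ on $Q$, where $z=z(s)$. By Lemma~\ref{l:torus} there is a subspace $L$ of $\Lambda_s$ of dimension $2z$ on which $\langle\ ,\ \rangle$ is non-degenerate. Multiplication by $\alpha'\in L$ is a morphism $K\to K[1]$ over $U_s$, so that it raises the perverse filtration by at most $1$. It therefore induces an operator of bidegree $(1,1)$ on $U'$, and by composition on $Q$. These operators anticommute. Since $\iota_\alpha$ is a derivation, we have
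\[
\iota_\alpha\circ\alpha'+\alpha'\circ\iota_\alpha=\langle\alpha,\alpha'\rangle .
\]
Thus $Q$ is a module over the Clifford algebra of $L\oplus L^\vee$, and
$Q=(\bigwedge L)\otimes Q_0$,
with $Q_0$ the common kernel of the $\iota_\alpha$ for $\alpha\in L$. In particular the Koszul complex $Q\otimes\Sym(L^\vee)$ has cohomology $Q_0$.

Multiplication by a generator of $\bigwedge^{2z}L$ is injective on $Q_0$ and has bidegree $(2z,2z)$. Hence on $Q_0$ we have $i+2z\ge2(k+2z)-2z$, that is, $i\ge2k$. Finally the cohomology of \eqref{e:koszul} is bounded by $Q_0\otimes\Sym((\Lambda_s/L)^\vee)$, and \eqref{e:ineq} follows.
\end{proof}

\section{Formal deformation and splitting of the perverse filtration}

Write $F$ for the Hodge filtration on smooth forms. The decomposition \eqref{e:dec} comes from one of the filtered direct image of the constant Hodge module \cite{Sa}. Applying the de Rham functor, we may thus regard it as an isomorphism
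\begin{equation}\label{e:fdec}
(f_*\sA_M,F)\,\simeq\,\bigoplus_k(K_k,F)
\end{equation}
in the filtered derived category of sheaves on $B$. The lowest summand comes from the constant Hodge module on $B$, and $f^*$ identifies it with $(\sA_B,F)$.

Fix $b$ in $B$. Let $V^p$ be the stalk at $b$ of $\bigoplus_qR^qf_*\Omega^p_M$, and put $V=\bigoplus_pV^p$. Then \eqref{e:fdec} gives a decomposition $V=\bigoplus V^p_k$, with $\bigoplus_pV_0^p=f^*\Omega^\bullet_{B,b}$. For an endomorphism $a$ of $V$, write $a_j$ for the component which raises $k$ by $j$. We need the following facts about the operators of multiplication by $\eta$ and $\sigma$.
\begin{itemize}
\item[(H1)] We have $\eta_j=0$ for $j>2$, and $(\eta_2)^l:V^p_{n-l}\to V^{p+l}_{n+l}$ is bijective for $l\ge0$.
\item[(H2)] We have $\sigma_j=0$ for $j>1$, and $(\sigma_1)^l:V^{n-l}_k\to V^{n+l}_{k+l}$ is bijective for $l\ge0$.
\end{itemize}
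The first is the relative hard Lefschetz theorem for Hodge modules. The second is Schnell's relative hard Lefschetz theorem for the symplectic form \cite{Sc}. It is proved there for $M$ K\"ahler but not necessarily compact, which suffices because the statement is local on $B$. It holds for any holomorphic symplectic form for which $f$ is Lagrangian.

For a $(0,1)$-form $v$ with values in $T^{1,0}M$, write $\iota_v$ for the derivation of $\sA_M$ of bidegree $(-1,1)$ which sends a $(1,0)$-form $\theta$ to $\theta\circ v$. The use of a Weyl element in the next proof follows the construction of an $\mathfrak{sl}_3$-action in \cite{Sc}.

\begin{lem}\label{l:opp}
Let $\sigma'$ be a holomorphic symplectic form for which $f$ is Lagrangian, and $\gamma$ be a $\bar\partial$-closed $(1,1)$-form on $B$. Define $v$ by $\iota_v\sigma'=\eta+f^*\gamma$. Then $\iota_v$ induces an endomorphism $e$ of $V$, and for every $m$
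\[
V\,=\,\Bigl(\bigoplus_{k<m}V_k\Bigr)\,\oplus\,\exp(e)\Bigl(\bigoplus_{p\ge m}V^p\Bigr).
\]
\end{lem}

\begin{proof}
We may suppose that $\sigma'=\sigma$. We have $\bar\partial v=0$, so that $e$ is defined. Since $\gamma$ is locally $\bar\partial$-exact, $[e,\sigma]=\eta$ on $V$.

By (H2), $\sigma_1$ is the raising operator of an action of $\mathfrak{sl}_2$ on $V$, with grading operator $h=p-n$. In particular $\operatorname{ad}\sigma_1$ is injective on endomorphisms of $h$-weight $-1$. Let $e_j$ be the highest non-zero component of $e$. If $j>1$, then $[e_j,\sigma_1]=\eta_{j+1}=0$, which is impossible. Thus $e_j=0$ for $j>1$, and $[e_1,\sigma_1]=\eta_2$. Also $[\sigma_1,\eta_2]=0$, because $\sigma$ and $\eta$ commute. Hence $e_1$ and $\eta_2$ span a two-dimensional representation of $\mathfrak{sl}_2$.

The operator $k-n-h/2$ commutes with $h$ and $\sigma_1$, and hence with $\mathfrak{sl}_2$. Conjugation by the Weyl element therefore sends $\eta_2$ to $\pm e_1$, and $k-n$ to $k-n-h=k-p$. By (H1), there is thus an $\mathfrak{sl}_2$-triple $(e_1,k-p,y)$, and it commutes with $k+p$.

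Now $e$ preserves the increasing filtration of $V$ by $k+p$, and induces $e_1$ on the graded pieces. We may therefore replace $e$ by $e_1$, and $V$ by the subspace where $k+p$ has a given value $c$. Put $l=c-2m$. On this subspace $p\ge m$ means $k-p\le l$, and $k<m$ means $k-p<-l$. We have
\[
\exp(e_1)=\exp(y)\,w\exp(y),
\]
where $w$ is the Weyl element of the second triple. Here $\exp(y)$ preserves each of the two subspaces in question, while $w$ sends the subspace $k-p\le l$ onto the subspace $k-p\ge-l$. The result follows.
\end{proof}

We now deform $M$ in the direction of $\eta$. For compact $M$ this is done by the twistor family, and formal versions under cohomological hypotheses on $M$ are given in \cite{KV}. In general the obstructions need not vanish, and we remove them using forms from the base. As in \cite{BDV}, we describe a complex structure as the kernel of a closed complex $2$-form.

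On Laurent series in $t$ with coefficients forms on $M$ or on $B$, define a decreasing filtration by
\[
W^m=\bigoplus_p\,t^{m-p}\sA^{p,\bullet}[[t]].
\]
It is complete, exhaustive and stable under $d$. Setting $t=1$ identifies each $\gr^m_W$ with the complex $(\sA,\bar\partial)$.

Call a $2$-form $\omega$ in $W^2$ on $M$ \emph{admissible} if its value at $t=0$, which is of type $(2,0)$, is non-degenerate on $T^{1,0}M$. The orthogonal of $T^{1,0}M$ for such an $\omega$ is a graph
\[
N_\omega=\{\overline X-v(\overline X)\,:\,\overline X\in T^{0,1}M\},\qquad v=tv_1+t^2v_2+\cdots,
\]
where $\iota_v\omega^{2,0}=\omega^{1,1}$. Identifying $N_\omega$ with $T^{0,1}M$, we regard restriction to $N_\omega$ as a map
\[
r_\omega:\sA(M)((t))\longrightarrow\sA^{0,\bullet}(M)((t)).
\]
It is $\exp(-\iota_v)$ followed by projection onto $\sA^{0,\bullet}$, and it sends $W^m$ to series divisible by $t^m$. Put $R(\omega)=r_\omega(\omega)$.

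\begin{lem}\label{l:def}
There is a closed admissible form $\omega$ with $R(\omega)=0$, for which $v_1$ is of the form considered in Lemma~\ref{l:opp}.
\end{lem}

\begin{proof}
We begin with three identities. Let $\omega$ be admissible. For local sections $X,Y,Z$ of $N_\omega$, the value $d\omega(X,Y,Z)$ is the cyclic sum of $X\omega(Y,Z)-\omega([X,Y],Z)$, and only the component of $[X,Y]$ in $N_\omega$ contributes. Hence if $R(\omega)$ is divisible by $t^m$, then
\begin{equation}\label{e:bianchi}
r_\omega(d\omega)\equiv\bar\partial R(\omega)\pmod{t^{m+1}}.
\end{equation}

Suppose that $\omega+\psi$ is also admissible. Write the elements of $N_{\omega+\psi}$ as $X+uX$, with $X$ in $N_\omega$ and $uX$ in $T^{1,0}M$. Then $u$ is determined by $(\omega+\psi)(uX,Z)=-\psi(X,Z)$ for $Z$ in $T^{1,0}M$, and
\[
(\omega+\psi)(X+uX,Y+uY)=\omega(X,Y)+\psi(X,Y)+\psi(uX,Y).
\]
If $\psi$ lies in $W^m$ with $m\ge3$, then $u$ is divisible by $t^{m-1}$, and the last term by $t^{2m-2}$. Thus $v_1$ is unchanged, and
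\begin{equation}\label{e:var}
R(\omega+\psi)\equiv R(\omega)+r_\omega(\psi)\pmod{t^{m+1}}.
\end{equation}

Suppose instead that $\omega=\sigma+t\eta$ and that $\psi\in W^2$ is a pullback from $B$. Since functions on $B$ Poisson commute, $df$ kills the vectors which correspond under $\sigma$ to covectors from $B$. Hence $\sigma^{-1}\psi^{2,0}$ has square $0$, so that $\omega+\psi$ is admissible. For the same reason the solution $u$ of $\sigma(uX,Z)=-\psi(X,Z)$ satisfies $df\circ u=0$. It is therefore the $u$ above, and $\psi(uX,Y)=0$. Thus in this case
\begin{equation}\label{e:var2}
R(\omega+\psi)=R(\omega)+r_\omega(\psi),\qquad r_{\omega+\psi}\circ f^*=r_\omega\circ f^*.
\end{equation}

For $\omega=\sigma+t\eta$, the map $r_\omega\circ f^*$ induces on each $\gr_W^m$ the same morphism of complexes
\[
q:(\sA(B),\bar\partial)\longrightarrow(\sA^{0,\bullet}(M),\bar\partial).
\]
It is obtained by taking global sections from a morphism of bounded complexes of fine sheaves on $B$. That morphism is a quasi-isomorphism, by the case $m=1$ of Lemma~\ref{l:opp}. Hence $q$ is a quasi-isomorphism.

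We construct by induction on $m\ge2$ admissible forms
\[
\omega=\sigma+t\eta+f^*\gamma+d\rho,\qquad\gamma\in W^2,\quad\rho\in t^2\sA^{0,1}(M)[[t]],
\]
such that $d\gamma\in W^m$, such that $R(\omega)$ is divisible by $t^m$, and such that $r_\omega\circ f^*$ induces $q$ on $\gr_W$. For $m=2$ take $\gamma=0$ and $\rho=0$.

Given $\omega$ for some $m$, let $\xi$ be the class of $d\gamma$ in $\gr_W^m$, and $\theta$ be the coefficient of $t^m$ in $R(\omega)$. Then $\bar\partial\xi=0$, and $q(\xi)=\bar\partial\theta$ by \eqref{e:bianchi}. Since the cone of $q$ is acyclic, there are a $2$-form $\gamma_m$ on $B$ and a $(0,1)$-form $\rho_m$ on $M$ with
\[
\xi=\bar\partial\gamma_m,\qquad\theta=q(\gamma_m)+\bar\partial\rho_m .
\]
Subtract $\sum_pt^{m-p}\gamma_m^{p,2-p}$ from $\gamma$, and $t^m\rho_m$ from $\rho$. The new $\omega$ has the required properties for $m+1$. For $m\ge3$ this follows from \eqref{e:var}. For $m=2$ we use \eqref{e:var2} for the change in $\gamma$. The term $t^2\bar\partial\rho_2$ is then simply subtracted from $R(\omega)$, and \eqref{e:var} applies to $t^2\partial\rho_2\in W^3$.

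The limit $\omega$ is closed, and $R(\omega)=0$. Its value at $t=0$ is $\sigma'=\sigma-f^*\gamma_2^{2,0}$. This is closed, and hence is a holomorphic symplectic form for which $f$ is Lagrangian. Finally $\iota_{v_1}\sigma'=\eta-f^*\gamma_2^{1,1}$, and $\bar\partial\gamma_2=0$ because $\xi=0$ for $m=2$.
\end{proof}

Put $\Bbbk=\C((t))$. Since each $M_s$ has finite-dimensional cohomology, the functor $s\mapsto\sA(M_s)((t))$ represents the commutative algebra $K_\Bbbk=K\otimes_\C\Bbbk$.

\begin{lem}\label{l:hodge}
The cdgas $\sA(M_s)((t))$ have decreasing filtrations $G$ by subcomplexes, natural in $s$, such that $G^0$ is the whole algebra, $G^kG^l\subset G^{k+l}$, and
\[
G^m\longrightarrow K_\Bbbk/P_{m-1}K_\Bbbk
\]
is a quasi-isomorphism for every $m$.
\end{lem}

\begin{proof}
Let $\omega$ be as in Lemma~\ref{l:def}. Since $R(\omega)=0$, the distribution $N_\omega$ is the kernel of $\omega$. Since $\omega$ is closed, $N_\omega$ is involutive. The algebra automorphism $\exp(\iota_v)$ sends the $(1,0)$-forms onto the annihilator of $N_\omega$. Thus
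\[
G^m=\exp(\iota_v)\bigl(F^m\sA(M_s)((t))\bigr)
\]
defines a multiplicative filtration. It is stable under $d$, because locally on $M$ it is the filtration by the powers of a differential ideal.

Choose filtered injective resolutions $I_k$ of the $(K_k,F)$, with finite filtrations, and represent \eqref{e:fdec} by a filtered morphism $f_*\sA_M\to\bigoplus I_k$. It is to be shown that
\begin{equation}\label{e:G}
G^m\longrightarrow\bigoplus_{k\ge m}I_k(U_s)((t))
\end{equation}
is a quasi-isomorphism. Define $W$ on the target as on the source, by giving $t$ weight $1$ and $F^p$ weight at least $p$. Then \eqref{e:G} is a morphism of complete and exhaustive filtered complexes.

The automorphism $\exp(\iota_v)$ preserves $W$, and induces $\exp(\iota_{v_1})$ on $\gr_W$. Hence each graded piece of \eqref{e:G} is obtained by taking sections over $U_s$ of
\[
\exp(\iota_{v_1})\Bigl(\bigoplus_{p\ge m}f_*\sA_M^{p,\bullet}\Bigr)\longrightarrow\bigoplus_{k\ge m}\gr_FI_k .
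\]
This is a morphism of bounded below complexes of sheaves which are acyclic on $U_s$, and by Lemma~\ref{l:opp} it is a quasi-isomorphism on stalks. The result follows.
\end{proof}

The two filtrations give a grading over $\Bbbk$. That gradings of cdgas descend along field extensions is an idea of Sullivan \cite{Su}. As $B$ need not be of finite type, we descend the Euler derivation, whose existence is a linear condition. Derivations are used in the derived category in a similar way in \cite{MSY2}.

\begin{thm}\label{t:main}
Let $f:M\to B$ be a Lagrangian fibration. Then there is a quasi-isomorphism of sheaves of cdgas $\bigoplus_{k\ge0}A_k\to\sA_f$ over $\Q$, with $dA_k\subset A_k$ and $A_kA_l\subset A_{k+l}$, such that each $A_k[n+k]$ is perverse.
\end{thm}

\begin{proof}
By Lemmas~\ref{l:perv} and \ref{l:hodge}, the families $(P_kK_\Bbbk)_k$ and $(G^k)_k$ are $\Z$-graded commutative algebras in $\Fun(\sS,D(\Bbbk))$. Both map to the graded algebra which is $K_\Bbbk$ in every degree. Their fibre product is a graded commutative algebra $S'$, together with a morphism of commutative algebras
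\begin{equation}\label{e:split}
\bigoplus_kS'_k\longrightarrow K_\Bbbk .
\end{equation}
Here $S'_k$ is the fibre of $P_kK_\Bbbk\to K_\Bbbk/G^k$. By Lemma~\ref{l:hodge}, this morphism restricts to an equivalence on $P_{k-1}K_\Bbbk$. Thus $S'_k$ maps isomorphically onto $\gr^P_kK_\Bbbk$, and \eqref{e:split} is an equivalence.

In characteristic $0$, commutative algebras in $\Fun(\sS,D(\Bbbk))$, graded or not, are modelled by functors from $\sS$ to cdgas, with the projective model structure \cite[\S4.5.4, \S7.1.4]{Lu}. We may thus suppose that $S'=\bigoplus_kS'_k$ is a functor to graded cdgas. Let $S$ be a cellular cofibrant replacement of the functor $s\mapsto A_{\mathrm{PL}}(M_s)$ over $\Q$. By the de Rham theorem and \eqref{e:split}, there is a quasi-isomorphism
\[
g:S\otimes_\Q\Bbbk\longrightarrow S'.
\]

Let $\epsilon$ be the derivation of $S'$ which is $k$ on $S'_k$. Since $S$ is cellular, the complex of derivations from $S$ to an $S$-module preserves quasi-isomorphisms of modules. There is thus a derivation $D':S\to S\otimes_\Q\Bbbk$ of degree $0$, commuting with $d$, such that $g\circ D'$ is homotopic to $\epsilon\circ g$. Choose a $\Q$-linear map $\Bbbk\to\Q$ which sends $1$ to $1$. Composing $D'$ with the induced morphism of $S$-modules $S\otimes_\Q\Bbbk\to S$ gives a derivation $D$ of $S$ which commutes with $d$.

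On $H^*(S_s)=H^*(M_s,\Q)$, the map $D'-k$ sends $P_k$ into $P_{k-1}\otimes\Bbbk$. Hence $D-k$ sends $P_k$ into $P_{k-1}$. It follows that $D$ is diagonalisable on $H^*(S_s)$, and that its eigenspace for $k$ is a complement to $P_{k-1}$ in $P_k$.

Now adjoin variables $x$ and $y$ of degree $0$ and $\delta$ of degree $1$, and consider the functor to cdgas
\[
A=S[x,y,\delta],\qquad d_A=d+\delta\Bigl(D-x\frac{\partial}{\partial x}-\frac{\partial}{\partial y}\Bigr).
\]
It is graded by the power of $x$. The summand $A_k$ is the homotopy fibre of $D-k-\partial/\partial y$ on $S[y]$. On $H^*(S_s)[y]$ this operator is surjective, with kernel the eigenspace of $D$ for $k$ in $H^*(S_s)$. Hence the morphism of cdgas $A\to S$ defined by $x\mapsto1$, $y\mapsto0$, $\delta\mapsto0$ is a quasi-isomorphism.

Regard $A$ as a sheaf on $B$, whose stalk on the interior of a simplex is its value at that simplex. The morphisms to the $A_{\mathrm{PL}}(M_s)$ define a morphism $A\to\sA_f$ of sheaves of cdgas, which is a quasi-isomorphism on stalks. Thus $A_k$ is a direct summand of $Rf_*\Q$. The cohomology of its stalk at $b$ is a complement to $P_{k-1}$ in $P_k\subset H^*(F_b,\Q)$. By \eqref{e:dec}, the perverse cohomology sheaves of $A_k$ in degrees other than $n+k$ therefore have zero stalks. Hence $A_k[n+k]$ is perverse.
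\end{proof}

It follows from Theorem~\ref{t:main} that the multiplicative monoid of $\Q$ acts on a model of $f$, with $[N]$ acting as $N^k$ on $R^kf_*\Q$ over $B^\circ$. The endomorphism $[0]$ is a retraction onto $A_0\simeq\Q_B$. Thus every Lagrangian fibration has a zero section in rational homotopy theory, even when it has multiple fibres. In the derived category the $A_k$ give a multiplicative decomposition of $Rf_*\Q$, which is Conjecture~0.2 of \cite{MSY2}.

The stalk of $A$ at $b$ is a model of the fibre $F_b$, and by Lemma~\ref{l:bounds} the weights of $H^i(F_b,\Q)$ lie between $i/2$ and $i$. Constructing the minimal model of this stalk with homogeneous generators, we find that all the generators have positive weight. Hence Massey products on $F_b$ are homogeneous, and the Malcev Lie algebra of $\pi_1(F_b)$ is the completion of a positively graded Lie algebra. For a simply connected finite complex with positive weights, the automorphism $[N]$ of the rational homotopy type is induced by a self-map whenever $N$ is sufficiently divisible (\cite{BMSS}, \cite{Mn}). A simply connected fibre of a Lagrangian fibration therefore has, for all such $N$, a continuous self-map which acts as $N^k$ on $\gr^P_kH^*(F_b,\Q)$.

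The construction is transcendental. It does not show that the projectors onto the $A_k$ are algebraic cycles when $f$ is algebraic, and it says nothing about Chow groups.

\end{document}
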